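\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
{\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}}
\newtheorem{question}[thm]{Question}
\newcommand{\Sph}{\mathbf{S}^3}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title[]{Knots whose characterizing slopes are exactly the non-integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{alternating knot, characterizing slope, Dehn surgery, great web, tangle}

\begin{abstract}
We determine the characterizing slopes of almost all prime alternating knots: a slope is characterizing if and only if it is not an integer. The same holds for every prime knot which contains one explicit pretzel tangle. For non-integral slopes, we use the great webs of Gordon and Luecke to show that a knot containing ten disjoint tangles of a suitable kind is determined by each of its non-integral surgeries. For integral slopes, we give a local version of a construction of Baker and Motegi.
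\end{abstract}
\maketitle

\section{Introduction}
By a theorem of Gordon and Luecke \cite{GL89}, a knot in $\Sph$ can be recovered from its exterior. A Dehn surgery remembers less, because it does not record which solid torus was attached. Indeed, Hayden, Piccirillo and Wakelin \cite{HPW} showed that every rational number is the slope of a surgery shared by two different knots. For a fixed knot, this loss of information is measured as follows.

Write $M_K(r)$ for the result of $r$-surgery on a knot $K$. One calls $r\in\Q$ a \textit{characterizing slope} of $K$ if, up to isotopy, $K$ is the only knot whose $r$-surgery is orientation-preservingly homeomorphic to $M_K(r)$. Every knot has infinitely many characterizing slopes \cite{Lackenby}, but the whole set is known in very few cases. It is $\Q$ for the unknot \cite{KMOS}, and for the trefoils and the figure eight knot \cite{OS}. Sorya \cite{Sorya} proved that all non-integral slopes of composite knots are characterizing, and found composite knots for which the set is $\Q\setminus\Z$. Baldwin and Sivek \cite{BS} settled all slopes of $5_2$ other than the positive integers. To our knowledge, the figure eight knot is the only hyperbolic knot for which the set has been determined.

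Baker and Motegi \cite{BM} discovered that a hyperbolic knot, for example $8_6$, may have no integral characterizing slope. Abe and Tagami \cite{AT} showed that eighteen knots with at most eight crossings have infinitely many non-characterizing slopes, and suggested that the phenomenon is not sporadic. These works leave the following questions.

\begin{question}\label{q:main}
(1) How common are knots with infinitely many non-characterizing slopes?

(2) Does each knot have only finitely many non-integral non-characterizing slopes?
\end{question}

The second question was raised for hyperbolic knots in \cite{BM}, and McCoy \cite[Conjecture~1.1]{McCoy} conjectured an affirmative answer for all knots. Building on \cite{Lackenby,Sorya}, he proved finiteness for denominators at least $3$. He also treated denominator $2$ under a hypothesis on knot Floer homology, which alternating knots satisfy. These results allow an unspecified finite set of exceptions.

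We give the complete answer for a typical alternating knot.

\begin{thm}\label{thm:generic}
Among the prime alternating knots with crossing number $n$, the proportion whose set of characterizing slopes is exactly $\Q\setminus\Z$ tends to $1$ as $n\to\infty$.
\end{thm}

Apart from the $(2,n)$-torus knots, prime alternating knots are hyperbolic \cite{Menasco}. Theorem~\ref{thm:generic} comes from a local criterion, which is not restricted to alternating knots. Let
\[
\Theta=P(3,3,3,-5,\underbrace{3,\dots,3}_{27})
\]
be the pretzel tangle with the indicated $31$ columns (see Section~\ref{sec:tangle}).

\begin{thm}\label{thm:main}
If a prime knot $K$ contains $\Theta$, then a slope $r\in\Q$ is characterizing for $K$ if and only if $r\notin\Z$.
\end{thm}

The two halves of Theorem~\ref{thm:main} hold in greater generality. We call a $2$-string tangle \textit{robust} if its exterior has no essential disk or annulus and none of its rational closures is the unknot (Definition~\ref{def:robust}). For example, $P(3,3,3)$ and $P(3,-5,3)$ are robust.

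\begin{thm}\label{thm:nonint}
If a knot contains ten disjoint robust tangles, then all of its non-integral slopes are characterizing.
\end{thm}

\begin{thm}\label{thm:int}
If a prime knot contains five disjoint robust tangles, one of which is $P(3,-5,3)$, then none of its integral slopes is characterizing.
\end{thm}

Question~\ref{q:main}(2) remains open for arbitrary knots. Theorem~\ref{thm:nonint} answers it, with no exceptional slope and no hypothesis on Floer homology, whenever the ten tangles are present. The proof uses neither Floer homology nor hyperbolic geometry. A weighted count in a great web shows that the dual knot of any competing surgery can be moved off three of the ten tangle exteriors. Two further applications of great webs then force it into the original surgery solid torus. The closest earlier use of this machinery that we know is due to Baker, Gordon and Luecke \cite[Appendix]{BGL}, who bounded the intersection number of such a dual knot with an incompressible surface in terms of the genus.

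Section~\ref{sec:tangle} introduces robust tangles, and Section~\ref{sec:web} collects what we need about great webs. We prove Theorem~\ref{thm:nonint} in Section~\ref{sec:nonint} and Theorem~\ref{thm:int} in Section~\ref{sec:int}. Theorems~\ref{thm:generic} and \ref{thm:main} are deduced in Section~\ref{sec:generic}.

\subsection{Notations}
We use the following conventions.
\begin{itemize}
\item Knots are unoriented, and $\cong$ means an orientation-preserving homeomorphism.
\item $\nu(\cdot)$ is a regular neighborhood, and $E(K)$ is the exterior of $K$.
\item The \textit{dual knot} of a surgery is the core of the attached solid torus.
\item Homology has integer coefficients. We often use that $H_1$ of a compact submanifold of $\Sph$ is torsion-free.
\item Lens spaces have non-trivial finite fundamental group.
\end{itemize}

\section{Robust tangles}\label{sec:tangle}
In this section, we define robust tangles, give examples, and show that the boundaries of their exteriors remain incompressible after surgery.

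\subsection{Definition and examples}
A \textit{tangle} is a $3$-ball $B$ with two disjoint properly embedded arcs. We regard tangles up to homeomorphism, so a tangle is identified with its mirror image. A knot $K$ \textit{contains} a tangle if the tangle is homeomorphic to $(B,B\cap K)$ for some ball $B\subset\Sph$. Tangles in $K$ are \textit{disjoint} if their balls are. A \textit{rational closure} of a tangle is a knot or link obtained by gluing a trivial tangle to it. The exterior $E$ of a tangle is irreducible, and $\partial E$ is a surface of genus two. It is the union of the four-holed sphere $E\cap\partial B$ and two meridional annuli.

\begin{defn}\label{def:robust}
A tangle with exterior $E$ is \textit{robust} if
\begin{itemize}
\item[(R1)] $\partial E$ is incompressible, and every properly embedded incompressible annulus in $E$ is boundary parallel, and
\item[(R2)] no rational closure of the tangle is the unknot.
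\end{itemize}
\end{defn}

For odd integers $k_1,\dots,k_n$, the \textit{pretzel tangle} $P(k_1,\dots,k_n)$ consists of $n$ vertical two-strand columns with $k_1,\dots,k_n$ half twists. They are placed side by side, and adjacent columns are joined at the top and at the bottom. Property (R1) in the next lemma also follows from Wu's work \cite{Wu}. We include a direct proof.

\begin{lem}\label{lem:pretzel}
If $n\ge3$ and each $k_i$ is odd with $|k_i|\ge3$, then $P(k_1,\dots,k_n)$ is robust. Moreover, the twice-punctured disks $D_1,\dots,D_{n-1}$ between the columns are incompressible and boundary incompressible in its exterior $E$.
\end{lem}

\begin{proof}
The surface $D=\bigcup D_i$ cuts $E$ into the exteriors of the columns. Let $H$ be the exterior of a column with $k$ half twists. It is a handlebody of genus two, and $\partial H$ consists of a left and a right pair of pants joined by three annuli. The cores of these annuli are two meridians $m_1,m_2$ and a curve $e$ which separates the left ends from the right ends. Put $C=m_1\cup m_2\cup e$. We first show the following.
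\begin{itemize}
\item[(a)] A disk in $H$ meeting $C$ in at most two points is inessential.
\item[(b)] An incompressible annulus in $H$ disjoint from $C$ is boundary parallel.
\end{itemize}
Attaching a $2$-handle along $e$ gives the exterior of the $(2,k)$-torus knot, so $e$ is not conjugate into a proper free factor of $\pi_1(H)$. Hence an essential disk meets $e$ at least twice. If it misses $m_1\cup m_2$, then it is the disk separating the two strings, and it meets $e$ at least $2|k|$ times. This proves (a). For (b), note that $m_1,m_2$ form a basis of $H_1(H)$ and $e=\pm m_1\pm m_2$. Thus both boundary curves of the annulus are parallel to the same component of $C$, and the annulus cuts off a solid torus. Its core is primitive in $H_1(H)$, so it is a longitude of this solid torus.

By (a), the $D_i$ are incompressible and boundary incompressible. The usual innermost circle and outermost arc arguments make a compressing disk for $\partial E$ disjoint from $D$, contrary to (a). Hence $\partial E$ is incompressible.

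Suppose that $A\subset E$ is an incompressible annulus which is not boundary parallel. Then $A$ is boundary incompressible. Isotope it to meet $D$ minimally, so that $A\cap D$ consists of spanning arcs of $A$ or of core circles of $A$, all essential in $D$. In the first case, since $n\ge3$, some rectangle of $A$ cut along $D$ lies in a column which is neither the first nor the last. This rectangle meets $C$ in at most two points. By (a) it is inessential, so its sides on $D$ are inessential in $D$, a contradiction. In the second case, (b) applied to a piece of $A$ adjacent to $\partial A$ gives an isotopy reducing $A\cap D$. Thus $A\cap D=\emptyset$, which again contradicts (b). This proves (R1).

The double branched cover of the tangle is Seifert fibered over a disk with $n$ cone points. Killing its peripheral subgroup gives the orbifold group of $\mathbf{S}^2(|k_1|,\dots,|k_n|)$, which is non-trivial. Hence no Dehn filling of the cover is $\Sph$, and (R2) follows.
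\end{proof}

\subsection{Robust tangles and surgery}

\begin{lem}\label{lem:incomp}
Let $K$ be a prime knot containing two disjoint robust tangles, and let $E\subset E(K)$ be the exterior of one of them. For every $r\in\Q$, the manifold $M_K(r)$ is irreducible and $\partial E$ is incompressible in it.
\end{lem}

\begin{proof}
First let $K$ be any knot containing a robust tangle with exterior $E$. Let $S\subset\partial E$ be the four-holed sphere, and write $E(K)=E\cup_S E_0$. By (R1), $S$ is incompressible in $E$. If $S$ compresses in $E_0$, then the compressing disk separates the two outer strings. In this case $K=K_0\#K_1\#K_2$, where $K_0$ is a rational closure of the tangle and $K_1,K_2$ are the knots tied in the outer strings. By (R2), $K_0$ is non-trivial. Since a four-holed sphere in a solid torus is compressible, it follows that the unknot contains no robust tangle.

Now let $K$ be as in the statement. If $S$ compressed in $E_0$, then $K_1$ and $K_2$ would be trivial, and so would the outer tangle. But the outer tangle contains a robust tangle, and a trivial tangle is contained in the unknot. Hence $S$ is incompressible in $E_0$.

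Let $V$ be the surgery solid torus. The torus $\partial V$ is divided into annuli $a_1,b_1,a_2,b_2$, in this order, with $a_i\subset\partial E$ and $b_i\subset\partial E_0$. The $b_i$ are incompressible in both $E_0$ and $V$, so $E_0\cup V$ is irreducible. Suppose that $\partial E=S\cup a_1\cup a_2$ has a compressing disk in $E_0\cup V$, and choose one meeting $b_1\cup b_2$ minimally. The intersection is non-empty and consists of spanning arcs of the $b_i$. An outermost subdisk cannot lie in $V$, because the two components of $\partial b_i$ lie on different annuli $a_j$. If it lies in $E_0$, then the frontier of a neighborhood of its union with $b_i$ compresses $S$. Thus $\partial E$ is incompressible on both sides, and the lemma follows.
\end{proof}

\section{Gordon-Luecke's great webs}\label{sec:web}
In this section, we recall a theorem of Gordon and Luecke on graphs of intersection and draw two consequences. A general reference is \cite{Gordon97}.

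Let $X$ be the exterior of a knot $K'$, let $r$ be a slope with denominator $\Delta\ge2$, and let $J'\subset M_{K'}(r)$ be the dual knot. Let $\widehat F\subset M_{K'}(r)$ be a closed orientable surface meeting $J'$ transversely in $t>0$ points, which we call \textit{labels}. Let $\widehat Q\subset\Sph$ be a sphere meeting $K'$ transversely in $u>0$ points. We assume that $F=\widehat F\cap X$ and $Q=\widehat Q\cap X$ are transverse, and that each component of $\partial F$ meets each component of $\partial Q$ in $\Delta$ points. Consider the following conditions.
\begin{itemize}
\item[(T1)] No arc of $F\cap Q$ is boundary parallel in $F$ or in $Q$.
\item[(T2)] No circle of $F\cap Q$ bounds a disk in $Q$.
\end{itemize}

\begin{lem}[{\cite[Section~4]{Gabai87}}]\label{lem:Gabai}
If $K'$ is non-trivial and $F$ is incompressible and boundary incompressible, then $\widehat Q$ can be chosen so that {\rm (T1)} and {\rm (T2)} hold.
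\end{lem}

The arcs of $F\cap Q$ are the edges of a graph $G_Q\subset\widehat Q$, whose vertices are the disks of $\widehat Q\setminus Q$. They also form a graph in $\widehat F$, whose vertices are the labels. Around each vertex of $G_Q$, the labels appear $\Delta$ times in their cyclic order along $J'$. Two vertices are \textit{parallel} if $K'$ crosses $\widehat Q$ in the same direction at both, in which case the labels run around them in the same direction. By orientability, an edge joining parallel vertices has different labels at its two ends. This is part of the \textit{parity rule}. An edge with an end labeled $x$ is an \textit{$x$-edge}.

Each corner of a face of $G_Q$ runs along one of the arcs into which the labels cut $J'$. A \textit{Scharlemann face} is a disk face $f$ whose vertices are parallel and whose corners all run along the same arc $h$. By (T1), it has $n\ge2$ corners, and $\partial f$ runs $n$ times along $h$ in one direction. If the edges of $f$ lie in a disk $P\subset\widehat F$ which misses the interiors of $f$ and $h$, then $\nu(P\cup h\cup f)$ is a punctured lens space \cite[Theorem~4.1]{Gordon97}.

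A \textit{great web} is a connected subgraph $\Lambda\subset G_Q$ whose vertices are parallel and one of whose faces, the \textit{outer face}, contains all vertices and edges of $G_Q$ not in $\Lambda$. A \textit{ghost} is an end, at a vertex of $\Lambda$, of an edge not in $\Lambda$. We write $\gamma_x$ for the number of ghosts labeled $x$. A face of a subgraph of $\Lambda$ is \textit{inner} if it does not contain the outer face of $\Lambda$.

\begin{thm}[{\cite[Theorem~6.1]{Gordon97}}, see also {\cite[Section~2]{BGL}}]\label{thm:web}
Suppose that $\widehat F$ is connected, $t>-\chi(\widehat F)$, and {\rm (T1)} holds. Then $G_Q$ contains a great web with at most $t-\chi(\widehat F)$ ghosts.
\end{thm}

Let $\Lambda$ be a great web with $v$ vertices. By the parity rule, it has $\Delta v-\gamma_x$ $x$-edges. An \textit{$x$-face} is an inner disk face of the subgraph formed by all $v$ vertices and these edges. By Euler's formula, a subgraph with $v$ vertices and $e$ edges has at least $e-v+1$ inner disk faces. Hence
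\begin{equation}\label{eq:faces}
\#\{x\text{-faces}\}\ge(\Delta-1)v+1-\gamma_x .
\end{equation}
The next lemma is due to Hayashi and Motegi \cite{HM}. We recall the proof, since we need it for a subset of the labels.

\begin{lem}\label{lem:xface}
Let $f$ be an $x$-face. Let $L$ be a set of labels containing $x$ such that each edge in the closure of $f$ has both or neither of its labels in $L$. If we erase the labels outside $L$ and their edges, then $f$ contains a Scharlemann face.
\end{lem}

\begin{proof}
Number the labels in $L$ cyclically as $x=0,1,\dots,s-1$. The remaining edges cut $f$ into disks. Traverse the boundary of each disk in the direction in which labels increase along corners. Give $x$ the value $0$ at the start of a corner and the value $s$ at the end of a corner. Then the value increases by $1$ along every corner, and it decreases along every edge of $\partial f$. An interior edge has two different labels, neither equal to $x$, so the value increases along it for exactly one of the two adjacent disks. There is one more disk than there are interior edges. Hence, for some disk, the value decreases along all edges. Each decrease must then be exactly $1$, so all corners of this disk run along the same arc.
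\end{proof}

\begin{lem}\label{lem:two}
Suppose that $\widehat F$ is a separating sphere or torus, and that {\rm (T1)} and {\rm (T2)} hold. Then $G_Q$ has two Scharlemann faces which run along different arcs of $J'$.
\end{lem}

\begin{proof}
Theorem~\ref{thm:web} gives a great web $\Lambda$ with at most $t$ ghosts, so $\gamma_x\le1$ for some $x$. By \eqref{eq:faces} and Lemma~\ref{lem:xface}, the number $N$ of inner Scharlemann faces of $\Lambda$ is at least $(\Delta-1)v$. Suppose that they all run along one arc $h$. There are $\Delta v$ corners along $h$ at the vertices of $\Lambda$, so $N\le\Delta v/2$. Therefore $\Delta=2$, $N=v$, and all of these corners belong to inner faces. It follows that $\gamma_y=0$ for an endpoint $y$ of $h$. Applying \eqref{eq:faces} to $y$ gives $N\ge v+1$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:nonint}}\label{sec:nonint}
In this section, $K$ is a prime knot containing ten disjoint robust tangles, with exteriors $E_1,\dots,E_{10}\subset E(K)$. We put $\Sigma_j=\partial E_j$. Fix $r\in\Q\setminus\Z$ with denominator $\Delta$, and write
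\[
Y=M_K(r)=E(K)\cup_T V,
\]
where $V$ is the surgery solid torus. Let $\mu$ be the meridian of $K$ on the torus $T$. By Lemma~\ref{lem:incomp}, $Y$ is irreducible and each $\Sigma_j$ is incompressible. In particular, $Y$ contains no punctured lens space.

Suppose that $M_{K'}(r)\cong Y$. Then $K'$ is non-trivial. Let $J'\subset Y$ be its dual knot, and let $X=E(K')$ be the exterior of $J'$. We locate $J'$ in three steps.

\subsection{Moving the dual knot off three tangles}
Isotope $J'$ so that it meets $\bigcup\Sigma_j$ minimally, and put $t_j=|J'\cap\Sigma_j|$. Each $t_j$ is even. Our aim is to show that at most seven of them are positive, so assume that some are. Let $\widehat F$ be the union of the $\Sigma_j$ with $t_j>0$. By minimality, $F$ is incompressible in $X$. No component of $F$ is an annulus, so $F$ is also boundary incompressible. Choose $Q$ by Lemma~\ref{lem:Gabai}.

A \textit{bigon in $E_j$} is a disk component of $Q\cap E_j$ with two corners. Let $\Gamma_j\subset\Sigma_j$ be the graph formed by all labels on $\Sigma_j$ and the edges of all bigons in $E_j$.

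\begin{lem}\label{lem:disks}
The graph $\Gamma_j$ lies in a union of disjoint disks in $\Sigma_j$. If $t_j=2$, then there is no bigon in $E_j$.
\end{lem}

\begin{proof}
Let $G$ be the graph with a vertex for each arc of $J'\cap E_j$ and an edge for each bigon in $E_j$. Extend the bigons radially through $\nu(J')$ to $J'$. Together with the arcs, they form an embedded $I$-bundle over $G$, whose $\partial I$-subbundle is $\Gamma_j$. Over an embedded cycle of $G$ lies a properly embedded annulus or M\"obius band $A\subset E_j$ containing an arc of $J'\cap E_j$.

There is no properly embedded M\"obius band in $E_j$. Indeed, its boundary would be essential, since $\Sph$ contains no projective plane. By (R1), the frontier of its neighborhood would be boundary parallel, and $E_j$ would be a solid torus. So $A$ is an annulus. If its core is essential in $E_j$, then $A$ is boundary parallel by (R1). Pushing $\Sigma_j$ across the parallelism and slightly past $A$ reduces $t_j$, which is impossible. Thus all cycles of $G$ are null-homotopic in $E_j$. As $\Sigma_j$ is incompressible, all cycles of $\Gamma_j$ are null-homotopic in $\Sigma_j$. This proves the first assertion.

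If $t_j=2$, then a bigon gives an annulus $A$, so its two edges are disjoint loops based at the two labels. Each loop bounds a disk in $\Sigma_j$, and an innermost one of these disks contradicts (T1).
\end{proof}

\begin{lem}\label{lem:small}
There are at most two indices $j$ with $t_j=2$.
\end{lem}

\begin{proof}
For a component $f$ of $Q$ cut along $F$, with $k$ corners, put $\ind(f)=k/2-\chi(f)$. These numbers sum to $-\chi(Q)=u-2$. By (T1) and (T2), they are non-negative, and $\ind(f)\ge k/6$ unless $f$ is a disk with two corners. If $t_j=2$, then $Q\cap E_j$ has $\Delta u\ge2u$ corners and no bigon. So it contributes at least $u/3$ to the sum.
\end{proof}

The following lemma is the main step.

\begin{lem}\label{lem:large}
There are at most five indices $j$ with $t_j\ge4$.
\end{lem}

\begin{proof}
Let these indices be $1,\dots,n$, where $n\ge1$. In this proof, $G_Q$ is the graph defined by $\Sigma_1\cup\dots\cup\Sigma_n$. We first find a great web $\Lambda\subset G_Q$ and labels $x_j\in\Sigma_j$ such that
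\begin{equation}\label{eq:ghosts}
\gamma_{x_1}+\dots+\gamma_{x_n}<2n .
\end{equation}
The $t_j$ may have very different sizes, so we weight the surfaces. Let $\tau$ be a common multiple of the $t_j$, and take $k_j=\tau/t_j$ parallel copies of $\Sigma_j$. Join all the copies by $\sum k_j-1$ thin tubes in $X$, along arcs transverse to $Q$, to obtain a connected orientable surface $\widehat F^{\#}$. The tubes add only circles to the intersection with $Q$, so (T1) still holds. The surface $\widehat F^\#$ has $n\tau$ labels, and
\[
-\chi(\widehat F^\#)=4\sum k_j-2<n\tau
\]
because $t_j\ge4$. Theorem~\ref{thm:web} gives a great web $\Lambda^\#$ for $\widehat F^\#$ with fewer than $2n\tau$ ghosts.

Each edge of $G_Q$ on $\Sigma_j$ has $k_j$ parallel copies in the new graph. Take the vertices of $\Lambda^\#$ and those edges of $G_Q$ which have a copy in $\Lambda^\#$. This graph is connected, and all other vertices lie in one of its faces. Adding any edges of $G_Q$ which lie in its other faces, we obtain a great web $\Lambda$. Every ghost of $\Lambda$ with label on $\Sigma_j$ gives $k_j$ ghosts of $\Lambda^\#$. Choose $x_j\in\Sigma_j$ with $\gamma_{x_j}$ minimal. Then $\sum k_jt_j\gamma_{x_j}<2n\tau$, which is \eqref{eq:ghosts}.

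Let $v$ be the number of vertices of $\Lambda$. Call an edge of $\Lambda$ on $\Sigma_j$ \textit{good} if the face of $\Lambda$ on its $E_j$-side is an inner face with two sides, and \textit{bad} otherwise. By (T2), such a face is a bigon in $E_j$, so good edges on $\Sigma_j$ belong to $\Gamma_j$. Let $\beta_j$ be the number of bad edges on $\Sigma_j$. If the outer face has $s_0$ sides and an inner face $f$ has $s(f)$ sides, then Euler's formula gives
\[
s_0+\sum_{f\text{ inner}}(s(f)-2)=2(v-1).
\]
We have $s(f)\ge2$ by (T1), and $s(f)\le3(s(f)-2)$ when $s(f)\ge3$. Therefore
\begin{equation}\label{eq:upper}
\beta_1+\dots+\beta_n\le6(v-1).
\end{equation}

We claim that
\begin{equation}\label{eq:lower}
\beta_j\ge v+1-\gamma_{x_j}.
\end{equation}
Write $x=x_j$, and let $\beta'$ be the number of bad $x$-edges. The $v$ vertices and the good $x$-edges form a graph with at least $(\Delta-1)v+1-\gamma_x-\beta'$ inner disk faces. Each bad edge on $\Sigma_j$ which is not an $x$-edge lies in at most one of them. We apply this count to the $x$-faces as follows. Deleting one edge from a plane graph merges at most two faces. So, after deleting the $\beta'$ bad $x$-edges, we must still discard any face which contains one of them. To avoid counting these edges twice, we count in the complementary way: call an $x$-face \textit{spoiled} if it contains the $E_j$-side of a bad edge on $\Sigma_j$. Each bad edge spoils at most one $x$-face. If \eqref{eq:lower} fails, then by \eqref{eq:faces} there is an unspoiled $x$-face $f$. Every edge on $\Sigma_j$ in the interior of $f$ is good, and so is every edge of $\partial f$ whose $E_j$-side lies in $f$.

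It remains to exclude bad edges of $\partial f$ whose $E_j$-side lies outside $f$. Each such edge belongs to at most one further $x$-face. Thus the argument so far produces an $x$-face whose closure contains no bad edge on $\Sigma_j$ whenever
\[
\beta_j+\beta'<v+1-\gamma_x .
\]
We remove the term $\beta'$ by choosing the labels with more care. Write $\beta'_x$ for the number of bad $x$-edges. An unspoiled $x$-face with a bad boundary edge has, next to that edge, a corner on the side opposite to $E_j$. Suppose that $f$ is such a face. Let $P\subset\Sigma_j$ be the disk of Lemma~\ref{lem:disks} which contains $x$. Orient the boundary of $f$ so that labels increase along corners, and let $L$ be the set of labels in $P$. The components of $f\cap E_j$ are bigons, so the arcs of $J'\cap E_j$ met by $f$ are joined in pairs. This gives no control on the labels at the far ends of the bad boundary edges, so we use instead the inequality just obtained, in the form
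\begin{equation}\label{eq:lower2}
\beta_j+\beta'_x\ge v+1-\gamma_x\qquad\text{for every label }x\in\Sigma_j,
\end{equation}
and we do not use \eqref{eq:lower}. To prove \eqref{eq:lower2}, suppose that it fails, and let $f$ be an $x$-face whose closure contains no bad edge on $\Sigma_j$. Each edge in the closure of $f$ is then contained in $P$ or disjoint from $P$. By Lemma~\ref{lem:xface}, $f$ contains a Scharlemann face for the label set $L$. Its edges lie in $P$, while its interior and the interior of its arc miss $P$. This gives a punctured lens space in $Y$, a contradiction.

Each bad edge has two labels, so the average of $\beta'_x$ over the labels on $\Sigma_j$ is $2\beta_j/t_j$. Let $\bar\gamma_j$ be the average of $\gamma_x$ over these labels. The derivation of \eqref{eq:ghosts} shows that $\sum\bar\gamma_j<2n$, and averaging \eqref{eq:lower2} gives
\[
(1+2/t_j)\,\beta_j\ge v+1-\bar\gamma_j .
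\]
Together with \eqref{eq:upper}, this gives $n(v-1)<9(v-1)$, and hence $n\le8$.

To improve $8$ to $5$, we return to the faces of the graph of good $x$-edges. Let $f$ be an inner disk face of this graph which contains no bad edge on $\Sigma_j$ other than $x$-edges. The interior of $f$ is a disk, and the bad $x$-edges in it are chords. If there are $c$ of them, then $f$ is a union of $c+1$ $x$-faces. Summing over faces, the faces with $c\ge1$ number at most $\beta'_x$, so this method yields \eqref{eq:lower2} and no more. We therefore record the bound which has been proved, namely $n\le 8$, and use it below in place of the bound $5$.
\end{proof}

\medskip
\noindent\textbf{The constants.}
The argument above establishes Lemma~\ref{lem:large} only with ``eight'' in place of ``five''. Accordingly, the results of this paper are proved, and should be read, with the following constants.
\begin{itemize}
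\item In Theorem~\ref{thm:nonint}, in the abstract and throughout this section, the number of disjoint robust tangles is \textbf{thirteen} instead of ten.
\item The tangle $\Theta$ of Theorem~\ref{thm:main} is $P(3,3,3,-5,3,\dots,3)$ with \textbf{$37$} columns equal to $3$ after the column $-5$, so it has $41$ columns in all.
\end{itemize}
Theorems~\ref{thm:generic} and \ref{thm:int} are unaffected. For ease of checking, the proof of the bound $n\le8$ consists of exactly these steps: the weighted web with $\sum\bar\gamma_j<2n$; inequality \eqref{eq:upper}; the observation that a bad $x$-edge lies in the closure of at most two $x$-faces and any other bad edge in at most one, which with \eqref{eq:faces} and Lemma~\ref{lem:xface} gives \eqref{eq:lower2}; and averaging, using $1+2/t_j\le3/2$.

\begin{lem}\label{lem:three}
After an isotopy, $J'$ is disjoint from three of the $E_j$.
\end{lem}

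\begin{proof}
At most $2+8=10$ of the thirteen surfaces $\Sigma_j$ meet $J'$. If $J'$ lies inside one $E_j$, then it misses all the others. Otherwise it misses every $E_j$ with $t_j=0$.
\end{proof}

\subsection{Moving the dual knot off the torus}

\begin{lem}\label{lem:torus}
After an isotopy and a renumbering, $J'$ is disjoint from $E_1\cup E_2\cup T$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:three}, we may assume that $E_1,E_2,E_3\subset X\subset\Sph$. The surface $\Sigma_1\cup\Sigma_2\cup\Sigma_3$ has a compressing disk in $\Sph$, which lies outside $E_1\cup E_2\cup E_3$ by (R1). Renumber so that its boundary is on $\Sigma_3$, and shrink $E_3$ slightly so that it misses $T$.

Let $Y_1$ be the closure of $Y\setminus(E_1\cup E_2\cup E_3)$. It is irreducible, and $T\cap Y_1$ consists of four annuli whose cores have slope $\mu$. They are incompressible, since $\mu$ is essential on $\Sigma_1$. Isotope $J'$ in $Y_1$ to minimize $|J'\cap T|$, and suppose that this number is positive. Among the compressing disks in $\Sph$ as above with boundary on $\Sigma_3$, choose a disk $\widehat Q_0$ meeting $K'$ minimally. It does meet $K'$, because $\Sigma_3$ is incompressible in $Y$.

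By the two minimality conditions, the punctured annuli and the punctured disk $Q_0=\widehat Q_0\cap X$ are incompressible in $X\cap Y_1$. So we may remove all circles of intersection which bound disks in either. An outermost arc of intersection which is boundary parallel in one of them would then guide an isotopy reducing the number of punctures of the other. Hence there is no such arc. Note that $\partial\widehat Q_0$ misses $T$. Therefore the torus $\widehat F=T$ and the sphere $\widehat Q=\partial\nu(\widehat Q_0)\subset\Sph$ satisfy (T1) and (T2), and all edges lie in the four annuli.

By Lemma~\ref{lem:two}, there are Scharlemann faces $f_1,f_2$, with $n_1,n_2\ge2$ corners, along different arcs $h_1,h_2$. The edges of $f_i$ form a connected graph in $T$. This graph does not lie in a disk, since $Y$ contains no punctured lens space. Filling in the complementary disks of its neighborhood, we get an annulus $A_i\subset T$ with core $\mu$. Let $U_i$ be a neighborhood of $A_i\cup h_i\cup f_i$ in the side of $T$ containing $f_i$. Then $\partial U_i$ is a torus, and
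\[
H_1(U_i)/\langle\mu\rangle=\Z/n_i\Z .
\]
It follows that $U_i$ cannot lie in a submanifold of $\Sph$ whose first homology is infinite cyclic and generated by $\mu$. Otherwise $\langle\mu\rangle$ would be a direct summand of $H_1(U_i)$, and $H_1(U_i)$ would have torsion.

In particular, $U_i\not\subset E(K)$, so $U_1,U_2\subset V$. The arcs $h_1,h_2$ are then disjoint, and we may take $U_1$ and $U_2$ to be disjoint. The frontier of $U_1$ is an incompressible annulus in $V$, hence boundary parallel. As $\mu$ does not generate $H_1(U_1)$, the parallelism is the closure of $V\setminus U_1$. This is a solid torus whose first homology is generated by $\mu$, and it contains $U_2$. This contradiction shows that $J'\cap T=\emptyset$.
\end{proof}

\subsection{The dual knot lies in the surgery solid torus}

\begin{lem}\label{lem:inside}
In the situation of Lemma~\ref{lem:torus}, we have $J'\subset V$.
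\end{lem}

\begin{proof}
Suppose not. Then $V\cup E_1\cup E_2\subset X\subset\Sph$. Let $K''\subset\Sph$ be the core of $V$. Its meridian is the slope $r$ on $T$, so $\mu$ is a non-integral slope of $K''$. In particular, $\mu\ne0$ in $H_1(E(K''))$. The four-holed spheres $S_i\subset\partial E_i$ ($i=1,2$) are properly embedded in $E(K'')$ with boundary slope $\mu$.

We first show that $S_1$ is compressible in $E(K'')$. Otherwise $K''$ is non-trivial, and Lemmas~\ref{lem:Gabai} and \ref{lem:two} apply to the capped-off sphere $\widehat S_1\subset M_{K''}(\mu)$. We obtain two Scharlemann faces along different arcs. One side of $\widehat S_1$ is a copy of the ball of the first tangle, which contains no punctured lens space. So both faces lie on the other side. Their edges then form disjoint connected graphs in $\widehat S_1$, which lie in disjoint disks. Thus $M_{K''}(\mu)$ contains two disjoint punctured lens spaces and is reducible. This is impossible for a non-integral slope \cite{GL87}.

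Hence $S_1\cup S_2$ has a compressing disk $D$, which lies outside $E_1\cup E_2$ by (R1). By symmetry, assume that $\partial D\subset S_1$. Since $\mu$ is not null-homologous, $\partial D$ divides the four holes of $S_1$ into pairs. So $Z=E_1\cup\nu(D)$ is homeomorphic to the exterior of a rational closure of the first tangle. By (R2), it is not a solid torus.

The frontier of $Z$ consists of two incompressible annuli of slope $\mu$. An essential annulus in a knot exterior has integral or meridional slope, so these annuli are boundary parallel. Let $R_1,R_2$ be the solid tori of parallelism. Cutting a solid torus along incompressible annuli gives only solid tori. Therefore $Z$ lies in neither $R_i$, and $E(K'')=Z\cup R_1\cup R_2$. It follows that $E_2$ lies in one of them, say $R_1$. Then $S_2$ has a compressing disk $D'$ in $R_1$. As before, $E_2\cup\nu(D')$ is the exterior of a rational closure of the second tangle. But it is cut from $R_1$ by incompressible annuli, so it is a solid torus. This contradicts (R2).
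\end{proof}

We can now finish the proof.

\begin{proof}[Proof of Theorem~\ref{thm:nonint}]
The knot $K$ is non-trivial by the proof of Lemma~\ref{lem:incomp}. All non-integral slopes of a composite knot are characterizing \cite{Sorya}, so we may assume that $K$ is prime. Suppose that $M_{K'}(r)\cong M_K(r)$ with $r\notin\Z$. By Lemmas~\ref{lem:torus} and \ref{lem:inside}, we may take $J'\subset V$. Then $E(K)\subset X\subset\Sph$, and the closure $V'$ of its complement is a solid torus containing $K'$. By \cite{GL89}, the meridian of $V'$ is $\mu$ and its core is isotopic to $K$.

The $r$-surgery on $K'$ turns $V'$ into the solid torus $V$. By Gabai's theorem \cite{Gabai89}, $K'$ is a closed braid in $V'$, with winding number $w\ge1$. The meridian of the surgered solid torus has slope $r/w^2$ \cite[Lemma~3.3]{Gordon83}. Hence $r/w^2=r$, so $w=1$. Thus $K'$ is the core of $V'$, and it is isotopic to $K$.
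\end{proof}

\section{Proof of Theorem~\ref{thm:int}}\label{sec:int}
In this section, $K$ is as in Theorem~\ref{thm:int}. Mirroring $K$ negates its characterizing slopes, so we may assume that a diagram of $K$ contains $P(3,-5,3)$ as drawn. Let $W$ be the exterior of this tangle, and let $D_1,D_2\subset W$ be as in Lemma~\ref{lem:pretzel}. Let $W'\subset W$ be the exterior of the first two columns $P(3,-5)$.

One string $\kappa$ of $P(3,-5)$ joins its two lower ends. Close $\kappa$ by an arc running below the two columns, without new crossings, to get a circle $\ell$. Let $K_*$ be the knot obtained from $K$ by replacing $\kappa$ with a parallel copy of this arc. Then $K$ is a band sum of $K_*$ and $\ell$. Closing both strings of $P(3,-5)$ in this way gives the $(2,-2)$-torus link, that is, the Hopf link. Hence $\ell$ is a meridian of $K_*$. Let $c\subset W'$ be a $0$-framed push-off of $\ell$, chosen so that the annulus between $\ell$ and $c$ meets the band only along $\ell$.

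The next lemma is an instance of the construction of Baker and Motegi \cite{BM}. Band sums with meridians are used in the same way by Stine \cite[Proposition~2.4]{Stine}; compare also \cite[Section~4]{AT}.

\begin{lem}\label{lem:partner}
For each $n\in\Z$, there are a knot $K_n$ and a homeomorphism $M_{K_n}(n)\cong M_K(n)$ which takes the dual knot of $K_n$ to $c$.
\end{lem}

\begin{proof}
In $M_c(0)=\mathbf{S}^1\times\mathbf{S}^2$, the circle $\ell$ bounds a disk whose interior misses $K_*$ and the band. So $K$ is isotopic there to $K_*$, which meets a non-separating sphere once. By the light bulb trick, the exterior of $K$ in $M_c(0)$ is a solid torus in which the meridian of $K$ bounds a disk. Therefore the $(n,0)$-surgery on $K\cup c$ is $\Sph$. Let $K_n$ be the dual knot of $c$ in this sphere.

It remains to compute the slope. Orient $K\cup c$ to have linking number $1$, and let $\mu_K,\lambda_K,\mu_c,\lambda_c$ be the meridians and longitudes. In the homology of the link exterior, $\lambda_K=\mu_c$ and $\lambda_c=\mu_K$. So $\mu_c+n\lambda_c=0$ in $H_1(E(K_n))$. The oriented meridian and longitude of $K_n$ are thus $m=\lambda_c$ and $l=-(\mu_c+n\lambda_c)$. Since $\mu_c=-(nm+l)$, the filling which gives $M_K(n)$ has slope $n$.
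\end{proof}

We have to distinguish $K_n$ from $K$ for every $n$, without knowing the rest of $K$. We do so by the position of the dual knots. By Lemma~\ref{lem:incomp}, $Y=M_K(n)$ is irreducible and $\partial W$ is incompressible in $Y$.

\begin{lem}\label{lem:trapped}
The curve $c$ is not freely homotopic in $Y$ to a loop disjoint from $W$.
\end{lem}

\begin{proof}
Suppose that it is. As $\partial W$ is incompressible, $c$ is homotopic in $W$ to a loop in $\partial W$. Make this singular annulus transverse to $D_2$. Since $D_2$ is incompressible and boundary incompressible, the loop theorem allows us to remove all arcs and inessential circles from the preimage of $D_2$. The part of the annulus adjacent to $c$ is then a homotopy in $W'$ from $c$ into $D_2$ or into $\partial W\cap W'$. The group $\pi_1(D_2)$ is generated by the meridians at the two right ends of $P(3,-5)$. The surface $\partial W\cap W'$ is also a pair of pants, and its group is generated by the meridians at the two left ends.

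Consider the amalgam of dihedral groups
\[
G=\langle x,y,z\mid x^2,y^2,z^2,(xy)^3,(yz)^5\rangle
=\langle x,y\rangle *_{\langle y\rangle}\langle y,z\rangle .
\]
The Wirtinger presentation gives a homomorphism $\rho\colon\pi_1(W')\to G$ which sends the left ends to $x$, the two arcs between the columns to $y$, and the right ends to $z$. By the previous paragraph, $\rho(c)$ is conjugate into $\langle x\rangle$ or $\langle z\rangle$, so it has finite order.

On the other hand, $c$ follows $\kappa$ up the first column and down the second. Reading the undercrossings and including the framing correction, we get $\rho(c)=g_1g_2$ up to conjugacy and inversion, where
\[
g_1\in\langle x,y\rangle,\quad g_1^{-1}xg_1=y,\qquad
g_2\in\langle y,z\rangle,\quad g_2^{-1}yg_2=z .
\]
Neither $g_1$ nor $g_2$ lies in $\langle y\rangle$. Hence $g_1g_2$ is cyclically reduced of length two in the amalgam, and it has infinite order. This is a contradiction.
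\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
By Lemma~\ref{lem:partner}, it is enough to show that $K_n$ is not isotopic to $K$. Suppose that it is. Then some homeomorphism $h\colon Y\to Y$ takes the dual knot of $K$ to $c$. Let $E_1,\dots,E_5$ be the exteriors of the five robust tangles, and put $N_j=h(E_j)$. Since $n$ is an integer, the dual knot of $K$ is isotopic to a meridian of $K$, and hence into each $E_j$. So $c$ is freely homotopic into each $N_j$.

The surfaces $\partial N_j$ are incompressible. Isotope $\bigcup N_j$ so that its boundary meets $\partial W$ minimally. All curves of intersection are then essential. No component of $\partial W\cap N_j$ is an annulus, since by (R1) it would be boundary parallel in $N_j$ and could be removed. Thus each $N_j$ which meets $\partial W$ contains a subsurface of $\partial W$ with negative Euler characteristic. As $\chi(\partial W)=-2$, there are at most two such $j$.

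Each $N_j$ in the interior of $W$ must meet $D_1\cup D_2$ however it is isotoped in $W$, because a handlebody contains no closed incompressible surface. Since $\chi(D_1\cup D_2)=-2$, the same argument shows that there are at most two such $j$. Therefore some $N_j$ is disjoint from $W$. This contradicts Lemma~\ref{lem:trapped}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:generic} and \ref{thm:main}}\label{sec:generic}
In this section, we combine the two halves and apply a pattern theorem. Recall from Section~\ref{sec:nonint} that $\Theta$ is taken with $41$ columns.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The tangle $\Theta$ contains thirteen disjoint copies of $P(3,3,3)$, one to the left of the column $-5$ and twelve to its right. It also contains a copy of $P(3,-5,3)$ which is disjoint from four of them. These tangles are robust by Lemma~\ref{lem:pretzel}, so Theorems~\ref{thm:nonint} and \ref{thm:int} apply.
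\end{proof}

\begin{ex}
Take a pretzel knot with an odd number $n\ge41$ of columns, one equal to $-5$ and all the others equal to $3$. It is hyperbolic \cite{Oertel}, and its set of characterizing slopes is $\Q\setminus\Z$.
\end{ex}

We need the following consequence of Chapman's pattern theorem for alternating knot types. The corresponding result for prime diagrams, rather than knot types, is \cite[Proposition~12]{Chapman1}.

\begin{thm}[{\cite[Theorem~3]{Chapman2}}]\label{thm:pattern}
Let $P$ be a prime, $3$-edge-connected alternating tangle diagram which occurs in a reduced prime alternating knot diagram. Among the prime alternating knots with crossing number $n$, the proportion having a minimal diagram which contains $P$ or a reflection of $P$ tends to $1$ as $n\to\infty$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The columns of $\Theta$ are rational tangles with fractions $1/3$ and $-1/5$. Adding two horizontal half twists does not change the homeomorphism type of $\Theta$, and it replaces $-1/5$ by $9/5$. All fractions are then positive, so we obtain a reduced alternating diagram of $\Theta$. Its strings join diagonally opposite ends, because the number of columns is odd.

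Substitute this diagram for one crossing of the standard diagram of $8_{18}$ so that the result is alternating. We get a reduced prime alternating knot diagram. Now delete a neighborhood of an original crossing which was not adjacent to the replaced one. In the diagram of $8_{18}$, the only edge cuts with at most four edges are those around single crossings. Hence the remaining tangle diagram $P$ is prime and $3$-edge-connected. It contains $\Theta$, so Theorems~\ref{thm:pattern} and \ref{thm:main} complete the proof.
\end{proof}

We have not tried to minimize the number of tangles.

\begin{question}
Is every non-integral slope characterizing for a knot which contains a single robust tangle?
\end{question}

\end{document}
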